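# Shifting layers in parallel: the round complexity of approximate submodular minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chakrabarty, Chen and Khanna asked whether minimizing a bounded submodular function on $n$ elements to additive error $\varepsilon$ needs $\mathrm{poly}(n,1/\varepsilon)$ rounds of queries, or can be done in a number of rounds independent of $n$. We show that neither holds. We give an algorithm with $O(\varepsilon^{-1}\log n)$ rounds and $O(n\varepsilon^{-2}\log^3 n)$ queries. The best previous bound was $\tilde O(n^{1/3}\varepsilon^{-2/3})$ rounds. We also prove that $\Omega(\log n/\log\log n)$ rounds are necessary even for constant $\varepsilon$. The algorithm is loosely inspired by the layering-and-shift method that Ponniah and Xie introduced for relay networks.

## 1. Introduction

Let $V=\{1,\dots,n\}$ with $n\ge2$, and let $f:2^V\to[-1,1]$ be a submodular function given by an evaluation oracle. An *$\varepsilon$-minimizer* is a set $S$ with $f(S)\le\min f+\varepsilon$. An algorithm works in *rounds*: the queries of a round may depend only on its random bits and on the answers from earlier rounds. We count rounds and queries, and allow real arithmetic.

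### Previous results

| Algorithm | Rounds | Queries |
|---|---|---|
| Lee, Sidford, Wong [11] | $\tilde O(n\log(1/\varepsilon))$ | $\tilde O(n^2\log(1/\varepsilon))$ |
| Axelrod, Liu, Sidford [1] | $\tilde O(n\varepsilon^{-2})$ | $\tilde O(n\varepsilon^{-2})$ |
| Chakrabarty, Graur, Jiang, Sidford [7] | $\tilde O(n^{1/3}\varepsilon^{-2/3})$ | $\tilde O(n^2\varepsilon^{-2})$ |
| **This paper** | $O(\varepsilon^{-1}\log n)$ | $O(n\varepsilon^{-2}\log^3n)$ |

Fewer rounds were known when $f$ has a very sparse minimizer [10]. For integer values in $[-M,M]$, two rounds suffice at the cost of $n^{O(M)}$ queries [7].

For exact minimization with polynomially many queries, Balkanski and Singer [2] proved a lower bound of $\Omega(\log n/\log\log n)$ rounds. It was raised to $\tilde\Omega(n^{1/3})$ by Chakrabarty, Chen and Khanna [5], and to $\Omega(n/\log n)$ for functions of exponential range in [6].

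For $\varepsilon$-minimization, [5] proves a lower bound of $\tilde\Omega(1/\varepsilon)$ rounds and poses the following problem, with $N$ the size of the ground set:

> "it is an interesting open question whether a poly$(N,1/\varepsilon)$-lower bound can be shown on the number of rounds, or whether one can achieve efficient $\varepsilon$-approximations in rounds independent of $N$."

The factor $n^{1/3}$ in [7] cannot be removed by generic convex optimization. Minimizing an $\ell_\infty$-Lipschitz convex function over the cube needs $\tilde\Omega(n^{1/3})$ rounds even at constant accuracy [13].

### New results

**Theorem 1.** For $0<\varepsilon<1$, a randomized algorithm finds an $\varepsilon$-minimizer with probability at least $2/3$, using $O(\varepsilon^{-1}\log n)$ rounds and $O(n\varepsilon^{-2}\log^3n)$ queries.

Running independent copies in parallel reduces the failure probability without adding rounds. Applying the theorem to $f/M$ with $\varepsilon=1/(2M)$ gives the following.

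**Corollary.** A submodular function with integer values in $[-M,M]$ can be minimized exactly, with probability at least $2/3$, in $O(M\log n)$ rounds and $O(nM^2\log^3n)$ queries.

The previous bound was $\tilde O(n^{1/3}M^{2/3})$ rounds [7]. Up to logarithms, the corollary improves it throughout the range $M\ll n$ where it is sublinear, while matching the sequential query bound of [1].

**Theorem 2.** Let $n$ be large and $n^{-1/5}\le\varepsilon<1/2$. Every randomized algorithm that makes at most $2^{n^{1/6}}$ queries and finds an $\varepsilon$-minimizer with probability at least $2/3$ needs
$$\Omega\Big(\frac{\log n}{\log\log n}+\frac1\varepsilon\Big)\quad\text{rounds.}$$

The first term is new. The second is due to [5], and we include a short proof to cover the stated range. In that range Theorem 1 is optimal within a factor $O(\log n)$, and for constant $\varepsilon$ within a factor $O(\log\log n)$. We do not close these remaining factors.

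### The idea

Ponniah and Xie [14] study when a rate vector is achievable in a relay network. They place the nodes in *layers*, and the layering determines rate bounds through conditional mutual informations. They then repeatedly *shift* the largest violated set by one layer. A set that is shifted forever separates from the other nodes and exhibits a violated cut constraint.

Our scheme is loosely analogous. We keep a layering, move elements by short shifts according to their marginal values, and read off the answer as a level set. Instead of shifting a largest violated set, we randomize the layering and let each element choose its own shift.

This works because of a monotonicity property of shifts. An element's marginal rises when it moves up, falls when others move up, and is unchanged when all move together. Hence a simultaneous shift of all $n$ elements affects an element no more than a shift of that element alone by twice the distance. This is what removes the polynomial dependence on $n$.

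We borrow several ideas. Randomized smoothing comes from [8, 7]. Our potential function is inspired by Sherman's area convexity [16], and our one-step prediction by optimistic gradient methods [15]. Batched level updates were used for matroid intersection in [3].

## 2. Preliminaries

In Sections 2–5 we assume $f(\emptyset)=0$, replacing $f$ by $(f-f(\emptyset))/2$ if necessary. For $L\subseteq V\setminus\{i\}$ put $\mu_i(L)=f(L\cup\{i\})-f(L)$. Then $|\mu_i|\le2$, and submodularity says that $\mu_i$ is nonincreasing. Write $s(S)=\sum_{i\in S}s_i$, and define the base polytope and the Lovász extension by
$$\mathcal B=\{s\in\mathbb R^n: s(S)\le f(S)\ \forall S,\ s(V)=f(V)\},\qquad F(Y)=\max_{s\in\mathcal B}\langle s,Y\rangle .$$

The *greedy vector* of an ordering of $V$ has $i$-th entry $\mu_i(\{\text{elements before }i\})$. We use the classical facts [9, 12] that every greedy vector lies in $\mathcal B$, and that the greedy vector $q(Y)$ of a decreasing ordering of $Y$ attains the maximum defining $F(Y)$.

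Thus $F$ is convex and $q(Y)$ is a subgradient at $Y$. Summation by parts gives
$$F(Y)=\int_{-C}^{C}f(\{i:Y_i>t\})\,dt-Cf(V)\qquad\text{for }Y\in[-C,C]^n. \tag{1}$$
Every $s\in\mathcal B$ satisfies
$$\|s\|_1=2s(\{i:s_i>0\})-f(V)\le3. \tag{2}$$

Let $\mathbf 1_i$ denote the $i$-th basis vector.

**Lemma 1 (simultaneous shifts).** For all $Y,d\in\mathbb R^n$,
$$F(Y+d)-F(Y)\le\tfrac12\sum_i\big[F(Y+2d_i\mathbf 1_i)-F(Y)\big].$$

*Proof.* Let $\Delta(d)=F(Y+d)-F(Y)$. By (1) and submodularity, $F(Y'\vee Y'')+F(Y'\wedge Y'')\le F(Y')+F(Y'')$. Hence $\Delta(d'+d'')\le\Delta(d')+\Delta(d'')$ whenever $d',d''$ have disjoint supports and are both nonnegative or both nonpositive. Write $d=d^+-d^-$. Convexity gives $\Delta(d)\le\frac12\Delta(2d^+)+\frac12\Delta(-2d^-)$. Now split each term into its coordinates. ∎

## 3. Randomized layerings

A *layering* $z$ gives each element a pair $z_i=(\theta_i,\lambda_i)\in\mathbb R^2$, its height and its width parameter. It is *admissible* if $|\lambda_i|\le1/10$ for all $i$. For vectors in $\mathbb R^2$, $|\cdot|$ is the Euclidean norm.

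Take independent uniform signs $\xi_i$ and independent mean-one exponential variables $\zeta_i$. Place element $i$ at the random position
$$Y_i=Y_i(z)=\theta_i+\xi_i(1+\lambda_i+\zeta_i).$$
Ties have probability zero. Define
$$G(z)=\mathbb E F(Y)+\frac1n\sum_i\lambda_i,\qquad s_i=\mathbb E\,q_i(Y),\qquad w_i=\mathbb E[\xi_iq_i(Y)]+\frac1n,$$
and let $g_i(z)=(s_i,w_i)$. Since $Y$ is affine in $z$, the function $G$ is convex and $g(z)$ is a subgradient at $z$. Also $s\in\mathcal B$.

We next express $g_i$ through a monotone function of one variable. Put
$$L_i(t)=\{j\ne i:Y_j>t\},\qquad X_i(t)=\mu_i(L_i(t)),\qquad m_i(t)=\mathbb E X_i(t).$$
Both $X_i$ and $m_i$ are nondecreasing, and $q_i(Y)=X_i(Y_i)$. Let $a_i=\theta_i-1-\lambda_i$ and $b_i=\theta_i+1+\lambda_i$. With $\zeta$ a fresh mean-one exponential variable, put
$$\alpha_i(h)=\mathbb E\,m_i(a_i-h-\zeta),\qquad \beta_i(h)=\mathbb E\,m_i(b_i+h+\zeta),\qquad W_i(h)=\beta_i(h)-\alpha_i(h).$$
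We omit the argument when $h=0$. The position $Y_i$ is independent of the function $X_i$, so
$$s_i=\frac{\beta_i+\alpha_i}2,\qquad w_i=\frac{\beta_i-\alpha_i}2+\frac1n. \tag{3}$$

Suppose $z$ is admissible. We have
$$e^{-h}W_i(h)=\int_h^\infty\big[m_i(b_i+u)-m_i(a_i-u)\big]e^{-u}\,du,$$
and the integrand is nonnegative for $u\ge-9/10$. Therefore
$$e^{-h}W_i(h)\ \text{ is nonnegative and nonincreasing on }[-9/10,\infty). \tag{4}$$
In particular, $w_i\ge1/n$ and $W_i\le2w_i$.

**Lemma 2 (stability under shifts).** Let $z$ be admissible and $\max_j|z'_j-z_j|\le\delta\le1/10$. Then, for every $i$,
$$|g_i(z')-g_i(z)|\le7\delta\,w_i(z).$$

*Proof.* Primes refer to $z'$. Put $h=2\sqrt2\,\delta$. With the same $\xi$ and $\zeta$ for both layerings, every $Y_j$, $a_j$ and $b_j$ moves by at most $h/2$. Thus
$$L_i(t+h/2)\subseteq L_i'(t)\subseteq L_i(t-h/2),$$
and so $m_i(t-h/2)\le m_i'(t)\le m_i(t+h/2)$. It follows that
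$$\beta_i(-h)\le\beta_i'\le\beta_i(h),\qquad \alpha_i(h)\le\alpha_i'\le\alpha_i(-h).$$

By (4), both $W_i(h)-W_i$ and $W_i-W_i(-h)$ are at most $(e^h-1)W_i$. The functions $\beta_i(\cdot)$ and $-\alpha_i(\cdot)$ are nondecreasing and sum to $W_i(\cdot)$. Hence $|\beta_i'-\beta_i|$ and $|\alpha_i'-\alpha_i|$ are each at most
$$(e^h-1)W_i\le3.5\,\delta\cdot2w_i .$$
Finally, (3) gives $|g_i'-g_i|^2=\frac12\big(|\beta_i'-\beta_i|^2+|\alpha_i'-\alpha_i|^2\big)$. ∎

**Lemma 3.** Let $z$ be admissible and $\max_j|z'_j-z_j|\le1/10$. Write $g=g(z)$, $g'=g(z')$ and $w=w(z)$. Then
$$G(z')-G(z)\le\langle g',z'-z\rangle-\frac1{56}\sum_i\frac{|g_i'-g_i|^2}{w_i}.$$

*Proof.* Put $d_i=(g_i'-g_i)/(28w_i)$. Lemma 2 gives $|d_i|\le1/40$. Let $z^{(i)}$ be $z$ with $z_i$ replaced by $z_i+2d_i$. Apply Lemma 1 inside the expectation, then the subgradient inequality at $z^{(i)}$, and then Lemma 2:
$$G(z+d)-G(z)\le\tfrac12\sum_i\big[G(z^{(i)})-G(z)\big]\le\sum_i\langle g_i(z^{(i)}),d_i\rangle\le\langle g,d\rangle+14\sum_iw_i|d_i|^2.$$
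Also $G(z+d)\ge G(z')+\langle g',z+d-z'\rangle$. Together these give
$$G(z')-G(z)\le\langle g',z'-z\rangle-\langle g'-g,d\rangle+14\sum_iw_i|d_i|^2.$$
Substituting the value of $d$ proves the lemma. ∎

## 4. The algorithm

Call a bounded random vector $\hat g=(\hat s,\hat w)$ a *$\sigma^2$-estimate* at $z$ if
$$\mathbb E\hat g=g(z)\qquad\text{and}\qquad \mathbb E\sum_i\frac{|\hat g_i-g_i(z)|^2}{w_i(z)}\le\sigma^2 .$$
Averaging $N$ independent estimates divides $\sigma^2$ by $N$ and takes no extra rounds.

**Lemma 4.** At any admissible $z$, an $O(\log n)$-estimate can be computed in one round with $O(n\log n)$ queries.

We prove this in Section 5. It is needed only for the query count. For the round bound one can instead average copies of $\hat g_i=(q_i(Y),\,\xi_iq_i(Y)+1/n)$, which is an $18n$-estimate by (2).

**Algorithm.** Fix $\eta=1/1000$, and start from $z_i^0=(0,\eta)$ for all $i$. For $t=0,\dots,T-1$:

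1. In one round, with fresh randomness, compute a $\sigma^2$-estimate $(\hat s^t,\hat w^t)$ at $z^t$.
2. Put $p^t=\sum_{k=1}^t\hat s^k$, so that $p^0=0$.
3. For each $i$, let $u_i^t=(x_i^t,y_i^t)$ be the unit vector in the direction of $\tilde v_i^t=(p_i^t+\hat s_i^t,\ \hat w_i^t)$. If $\tilde v_i^t=0$, take any unit vector.
4. Shift: set $\theta_i^{t+1}=\theta_i^t-\eta x_i^t$ and $\lambda_i^{t+1}=\eta y_i^t$.

In one last round, query the $n+1$ prefixes of a decreasing ordering of $\theta^T$. Return the prefix $S$ of smallest value.

An element whose accumulated marginal is negative moves up. It moves more slowly when $w_i$, the sensitivity of its marginal, is large. The width update compensates for changes in that sensitivity.

**Proposition 5.** The output satisfies
$$\mathbb Ef(S)-\min f\le\frac{1500\ln n+3500}{T}+13\sigma^2 .$$

*Proof.* For the analysis, draw an estimate at $z^T$ as well, so that $p^T$ is defined. All iterates are admissible, and $|z_i^{t+1}-z_i^t|\le3\eta$. Write $g^t=(s^t,w^t)=g(z^t)$ and
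$$v_i^t=(p_i^t,w_i^t),\qquad \nu_i^t=v_i^t/|v_i^t| .$$
Note that $|v_i^t|\ge w_i^t>0$. Set $u_i^{-1}=(0,1)=\nu_i^0$, so that $\lambda^t=\eta y^{t-1}$ for every $t\ge0$. The potential is
$$\Phi_t=G(z^t)-\langle w^t,\lambda^t\rangle+\eta\sum_i|v_i^t| .$$
We also use the nonnegative quantities
$$Q_t=\sum_i\frac{|g_i^{t+1}-g_i^t|^2}{w_i^t},\qquad A_t=\sum_i|v_i^t|\,|\nu_i^t-u_i^{t-1}|^2,\qquad B_t=\sum_i|v_i^t|\,|\nu_i^t-u_i^t|^2 .$$
Here $A_0=0$.

*Step 1: the change in one iteration.* By Lemma 3, the change in $G(z^t)-\langle w^t,\lambda^t\rangle$ from time $t$ to time $t+1$ is at most
$$-\eta\langle s^{t+1},x^t\rangle-\eta\langle w^{t+1}-w^t,y^{t-1}\rangle-Q_t/56. \tag{5}$$

For a unit vector $u$ and a vector $v\ne0$ with direction $\nu$, we have $|v|=\langle u,v\rangle+\frac12|v||\nu-u|^2$. Apply this with $u=u_i^t$ to both $v_i^{t+1}$ and $v_i^t$:
$$\sum_i\big(|v_i^{t+1}|-|v_i^t|\big)=\langle\hat s^{t+1},x^t\rangle+\langle w^{t+1}-w^t,y^t\rangle+\tfrac12(A_{t+1}-B_t). \tag{6}$$

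Since $|y_i^t-y_i^{t-1}|\le|\nu_i^t-u_i^t|+|\nu_i^t-u_i^{t-1}|$ and $w_i^t\le|v_i^t|$, the AM–GM inequality gives
$$\langle w^{t+1}-w^t,\,y^t-y^{t-1}\rangle\le Q_t+\tfrac12(A_t+B_t). \tag{7}$$

Combining (5), (6) and (7),
$$\Phi_{t+1}-\Phi_t\le\eta\langle\hat s^{t+1}-s^{t+1},x^t\rangle+\Big(\eta-\frac1{56}\Big)Q_t+\frac\eta2(A_t+A_{t+1}). \tag{8}$$
The first term on the right has mean zero, because $x^t$ and $z^{t+1}$ are fixed before $\hat s^{t+1}$ is drawn.

*Step 2: the prediction error.* If $\tilde v=|\tilde v|u$ for a unit vector $u$, then
$$|v||\nu-u|\le|v-\tilde v|+\big||\tilde v|-|v|\big|\le2|v-\tilde v| .$$
Therefore
$$A_{t+1}\le4\sum_i\frac{|v_i^{t+1}-\tilde v_i^t|^2}{w_i^{t+1}}.$$
Moreover,
$$v_i^{t+1}-\tilde v_i^t=(g_i^{t+1}-g_i^t)+(\hat s_i^{t+1}-s_i^{t+1},\,0)-(\hat g_i^t-g_i^t).$$
Lemma 2 gives $w_i^{t+1}\ge(1-21\eta)w_i^t\ge\frac{12}{13}w_i^t$. Using $|a+b+c|^2\le3(|a|^2+|b|^2+|c|^2)$, we obtain
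$$\mathbb EA_{t+1}\le13\,\mathbb EQ_t+25\sigma^2 .$$
Now sum (8) over $t$. Since $A_0=0$ and $14\eta<1/56$, the terms $\mathbb EQ_t$ have a negative total coefficient. Hence
$$\mathbb E\Phi_T\le\Phi_0+25\eta T\sigma^2. \tag{9}$$

*Step 3: the potential bounds the error.* The expected maximum of $n$ independent mean-one exponentials is at most $1+\ln n$. So (2) gives
$$\Phi_0=G(z^0)\le3(2+\eta+\ln n)+\eta .$$
Since $\mathbb EY(z)=\theta$, Jensen's inequality and (2) give
$$\Phi_T\ge F(\theta^T)-3\eta+\eta\|p^T\|_1 .$$

We have $\theta^T\in[-\eta T,\eta T]^n$, and every level set of $\theta^T$ was queried. So (1) gives
$$F(\theta^T)\ge\eta T\,\big(2f(S)-f(V)\big).$$
Let $S^*$ minimize $f$. The estimates are unbiased and each $s^t$ lies in $\mathcal B$, so
$$\mathbb E\|p^T\|_1\ge\mathbb E\big[p^T(V)-2p^T(S^*)\big]\ge T\big(f(V)-2f(S^*)\big).$$
Substituting these four bounds into (9) yields
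$$2\eta T\,\big(\mathbb Ef(S)-f(S^*)\big)\le3\ln n+7+25\eta T\sigma^2 .$$
Dividing by $2\eta T$ proves the proposition. ∎

**Proof of Theorem 1.** Take $T=O(\varepsilon^{-1}\log n)$, and in each round average $O(\varepsilon^{-1}\log n)$ estimates from Lemma 4. With suitable constants, Proposition 5 bounds the expected error by $\varepsilon/6$, which is $\varepsilon/3$ after undoing the normalization of $f$. Markov's inequality gives success probability at least $2/3$. Each round makes $O(n\varepsilon^{-1}\log^2n)$ queries. ∎

## 5. The estimator: proof of Lemma 4

Let $K=\lceil2\ln n\rceil$. Split $[0,\infty)$ into the intervals $I_k=[k,k+1)$ for $0\le k<K$ and $I_K=[K,\infty)$. Put $\pi_k=\Pr(\zeta\in I_k)$.

Draw one sample $Y$. Independently, draw $\omega_k$ from the exponential distribution conditioned on $I_k$, for each $k$. Define
$$\hat\beta_i=\sum_{k=0}^K\pi_kX_i(b_i+\omega_k),\qquad \hat\alpha_i=\sum_{k=0}^K\pi_kX_i(a_i-\omega_k),$$
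and form $\hat g_i$ from these as in (3). The estimate is unbiased and takes one round of $4n(K+1)$ queries. We always have $-2\le\hat\alpha_i\le\hat\beta_i\le2$.

In Steps 1 and 2 it suffices to treat $\hat\beta_i$. Indeed, replacing $f(S)$ by $f(V\setminus S)-f(V)$ and $Y$ by $-Y$ exchanges $\hat\beta_i$ with $-\hat\alpha_i$ almost surely. This negates $\mathcal B$. It preserves $w_i$, submodularity, the bound $|\mu_i|\le2$ and the bound $\|s\|_1\le3$ on $\mathcal B$, which are all that we use.

*Step 1: $\mathbb E|\hat\beta_i-\beta_i|=O(w_i)$.* We first show that for every $t$,
$$\mathbb E|X_i(t)-m_i(t)|\le2\big(m_i(t+3)-m_i(t-3)\big). \tag{10}$$
Let $L,L'$ be independent copies of $L_i(t)$. Form $L''$ by copying the membership of each element from $L$ or from $L'$ according to an independent fair coin. The pairs $(L,L'')$ and $(L',L'')$ have the same law. So the left side of (10) is at most
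$$\mathbb E|\mu_i(L)-\mu_i(L')|\le2\,\mathbb E|\mu_i(L)-\mu_i(L'')|\le2\,\mathbb E\big[\mu_i(L\cap L'')-\mu_i(L\cup L'')\big].$$

Each of the sets $L\cup L''$ and $L\cap L''$ has independent memberships. If $\Pr(j\in L)=p$, then the odds that $j$ belongs to them are, respectively,
$$\frac p{1-p}\cdot\frac{3-p}{2-p}\le\frac{2p}{1-p}\qquad\text{and}\qquad\frac p{1-p}\cdot\frac{1+p}{2+p}\ge\frac{p}{2(1-p)} .$$
As a function of $t$, the log-odds of $\{Y_j>t\}$ is constant on $[a_j,b_j]$, an interval of length at most $2.2$, and has slope at most $-1$ elsewhere. Moving $t$ by $3$ therefore changes it by at least $0.8>\ln2$. So there are couplings with $L\cup L''\subseteq L_i(t-3)$ and with $L\cap L''\supseteq L_i(t+3)$. This proves (10).

Now use the triangle inequality, (10), and the fact that $m_i(b_i+\zeta)\ge\alpha_i$:
$$\mathbb E|\hat\beta_i-\beta_i|\le\mathbb E|X_i(b_i+\zeta)-m_i(b_i+\zeta)|+\mathbb E|m_i(b_i+\zeta)-\beta_i|\le2\big(\beta_i(3)-\beta_i(-3)\big)+2W_i .$$
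Since $\beta_i(-3)\ge\alpha_i(3)$, property (4) bounds this by $2W_i(3)+2W_i\le(2e^3+2)W_i=O(w_i)$.

*Step 2: there are constants $c_i^+\ge0$ with $\sum_ic_i^+=O(K)$ and $\Pr(\hat\beta_i>c_i^+)\le Ke^{-K}$.* We use the thinning argument of Bollobás and Thomason [4]. Let $R$ contain each element independently with probability $1/K$, independently of $Y$. Put
$$\psi_i(t)=\mathbb E\max\{0,\mu_i(L_i(t)\cap R)\}.$$
This function is nonnegative and nondecreasing.

Order $R$ by decreasing $Y$, and put the other elements after it. In the resulting greedy vector, each $i\in R$ has entry $\mu_i(L_i(Y_i)\cap R)$. Apply (2) to this vector, keep only the entries with $i\in R$ and $\xi_i=1$, and take expectations. This gives
$$\sum_i\mathbb E\,\psi_i(b_i+\zeta)\le6K. \tag{11}$$

Since $1-(1-p/K)^K\le p$, the union of $K$ independent copies of $L_i(t)\cap R$ can be coupled to lie inside $L_i(t)$. Then $X_i(t)$ is at most the marginal of $i$ on each copy. Markov's inequality, applied to each copy, gives
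$$\Pr\big(X_i(t)>e\,\psi_i(t)\big)\le e^{-K}.$$
Use this at $t=b_i+1,\dots,b_i+K$. Except with probability at most $Ke^{-K}$,
$$\hat\beta_i\le e\sum_{k<K}\pi_k\,\psi_i(b_i+k+1)+2e^{-K}\le e^2\,\mathbb E\,\psi_i(b_i+\zeta)+2e^{-K}=:c_i^+ .$$
The second inequality uses $\pi_k=e\Pr(k+1\le\zeta<k+2)$ for $k<K$. By (11), $\sum_ic_i^+=O(K)$.

*Step 3: the variance.* Let $c_i^-$ be the corresponding constants for $-\hat\alpha_i$, and put $c_i=c_i^++c_i^-+|\alpha_i|+|\beta_i|$. By (2), $\sum_i(|\alpha_i|+|\beta_i|)\le6$, so $\sum_ic_i=O(K)$.

Except with probability at most $2Ke^{-K}$, we have $-c_i^-\le\hat\alpha_i\le\hat\beta_i\le c_i^+$, and then both estimation errors are at most $c_i$. They are always at most $4$. So Step 1 gives
$$\mathbb E|\hat g_i-g_i|^2\le O(c_iw_i)+32Ke^{-K}.$$
Divide by $w_i\ge1/n$ and sum over $i$. The total is at most $O(K)+32Kn^2e^{-K}=O(\log n)$. ∎

## 6. The lower bound: proof of Theorem 2

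We use the hidden-partition framework of [2, 5]. Give the elements independent, identically distributed labels in $\{1,\dots,r\}$, where $r\ge3$. Let $P_j$ be the set of elements with label $j$. The submodular function $f$ will depend on the labels.

**Lemma 6.** Suppose there are functions $f_1,\dots,f_{r-2}$, with $f_t$ determined by $P_1,\dots,P_t$, such that:

- **(a)** For every $t$, every set $S$ and every value of $P_1,\dots,P_{t-1}$, the conditional probability that $f(S)\ne f_t(S)$ is at most $2^{-n^{1/5}}$.
- **(b)** With probability $1-o(1)$, we have $f_{r-2}\ge0$ everywhere and $\min f<-\varepsilon$.

Then an algorithm with at most $r-3$ rounds and $2^{n^{1/6}}$ queries finds an $\varepsilon$-minimizer of $f$ with probability $o(1)$.

*Proof.* Fix the algorithm's random bits. We may assume that it obeys its round and query limits whatever answers it receives. Simulate it, answering round $t$ with $f_t$, and treat its output as a query in round $r-2$.

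In the simulation, the queries of round $t$ are determined by $P_1,\dots,P_{t-1}$. By (a) and a union bound, all simulated answers agree with $f$ with probability $1-o(1)$. In that event the real run equals the simulated run, and its output $S$ satisfies $f(S)=f_{r-2}(S)$. Now apply (b). ∎

### The term $\log n/\log\log n$

As in [2], the parts shrink geometrically. We use two matroids in which alternate parts mask their successors. This keeps the optimality gap a constant fraction of the range.

Put
$$r=\Big\lfloor\frac{\ln n}{4\ln\ln n}\Big\rfloor,\qquad c=\lceil n^{1/4}\rceil,\qquad k=2rc .$$
Choose label $j$ with probability proportional to $(24r)^{-j}$. Define
$$\rho_{\rm odd}(S)=\min\Big\{k,\ \sum_{j\text{ odd}}\min(c,|S\cap P_j|)+\sum_{j\text{ even}}|S\cap P_j|\Big\},$$
and define $\rho_{\rm even}$ with the parities exchanged. These are rank functions of truncated partition matroids. Hence
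$$f(S)=\frac{\rho_{\rm odd}(S)+\rho_{\rm even}(V\setminus S)-k}{k}$$
is submodular with values in $[-1,1]$. Define $f_t$ in the same way, but with the cap $c$ removed from every part $P_j$ with $j>t$. It depends only on $P_1,\dots,P_t$.

*Condition (b).* The union of the odd parts has value at most $(rc-k)/k=-1/2<-\varepsilon$. For large $n$ we have $(24r)^r\le\sqrt n$, so $\mathbb E|P_r|\ge\sqrt n\ge2k$. Thus $|P_r|\ge k$ with probability $1-o(1)$. In that event every $S$ satisfies
$$k\,f_{r-2}(S)\ge\min(k,|S\cap P_r|)+\min(k,|P_r\setminus S|)-k\ge0 .$$

*Condition (a).* Suppose that removing the caps changes $\rho_{\rm odd}(S)$. Then $\rho_{\rm odd}(S)<k$, and some odd $j>t$ has $|S\cap P_j|>c$. The part $P_{j-1}$ is uncapped in $\rho_{\rm odd}$, so
$$|S\cap P_j|>c\quad\text{and}\quad|S\cap P_{j-1}|<k. \tag{12}$$
Given $P_1,\dots,P_{t-1}$, these two counts are binomial, with means $\kappa$ and $24r\kappa$ for some $\kappa\ge0$. We apply Chernoff bounds in two cases.

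- If $\kappa\le c/6$, the first event in (12) has probability at most $2^{-c}$.
- If $\kappa>c/6$, then $24r\kappa>2k$, and the second event has probability at most $e^{-k/4}\le2^{-c}$.

The same argument applies to $\rho_{\rm even}(V\setminus S)$. The total probability is at most $r2^{-c}\le2^{-n^{1/5}}$.

Lemma 6 now shows that more than $r-3=\Omega(\log n/\log\log n)$ rounds are needed.

### The term $1/\varepsilon$

This is a variant of the construction in [5]. Let $r=\lfloor1/(40\varepsilon)\rfloor$. We may assume $r\ge4$, since otherwise the first term already dominates.

Let $U_j=P_j\cup\dots\cup P_r$, and choose the labels so that $\Pr(i\in U_j)=\tau_j:=1-(j-1)/(2r)$ for $1\le j\le r$. Put
$$\phi_j(S)=|S\cap U_j|-\frac{n\tau_j}2+\frac{n\tau_j^2}{16r},$$
$$n\,f(S)=|S|-\max_{j\text{ odd or }j=r}\phi_j(S)^+-\max_{j\text{ even or }j=r}\phi_j(S)^+ ,$$
where $x^+=\max(x,0)$.

Each maximum ranges over functions of the form $|S\cap U|+\text{constant}$, with $U$ in a chain of sets that includes $\emptyset$. Such a maximum is supermodular, because for $U\supseteq U'$,
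$$|S\cap U|+|S'\cap U'|\le|(S\cup S')\cap U|+|S\cap S'\cap U'| .$$
Each maximum also lies in $[0,|S|]$. So $f$ is submodular with values in $[-1,1]$. Define $f_t$ by keeping only the indices $j\le t+1$. It depends only on $P_1,\dots,P_t$.

Let $D=n/(200r^2)$. By Hoeffding's inequality, any $r$ binomial counts with at most $n$ trials each are all within $D$ of their means, except with probability at most $2r\exp(-n/(20000r^4))$. This is at most $2^{-n^{1/5}}$, because $r\le n^{1/5}/40$.

*Condition (a).* Given $P_1,\dots,P_{t-1}$, the mean of $|S\cap U_j|$ is proportional to $\tau_j$ for $j\ge t$. So for $t\le a<j\le r$,
$$\mathbb E\phi_j=\frac{\tau_j}{\tau_a}\mathbb E\phi_a-\frac{n\tau_j(\tau_a-\tau_j)}{16r}\le(\mathbb E\phi_a)^+-\frac n{64r^2}.$$
When all deviations are at most $D$, we get $\phi_j\le\phi_a^+$ for both $a=t$ and $a=t+1$ and all $j>t+1$. Then $f(S)=f_t(S)$.

*Condition (b).* Suppose $\big||U_j|-n\tau_j\big|\le D$ for all $j$. Then
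$$nf(U_r)\le D-\frac{n}{32r}<-\frac n{40r}\le-n\varepsilon .$$
The two maxima in $f_{r-2}$ use disjoint sets of indices. We always have $|S|-\phi_j(S)\ge0$, and for $a<b$,
$$|S|-\phi_a(S)-\phi_b(S)\ge-|U_b|+\frac{n(\tau_a+\tau_b)}2-\frac n{8r}\ge\frac n{4r}-D-\frac n{8r}>0 .$$
Hence $f_{r-2}\ge0$ everywhere.

Lemma 6 shows that $\Omega(1/\varepsilon)$ rounds are needed. The larger of our two lower bounds is at least half their sum, which proves Theorem 2. ∎

## References

1. B. Axelrod, Y. P. Liu, A. Sidford. Near-optimal approximate discrete and continuous submodular function minimization. SODA 2020. arXiv:1909.00171.
2. E. Balkanski, Y. Singer. A lower bound for parallel submodular minimization. STOC 2020.
3. J. Blikstad, T.-W. Tu. Efficient matroid intersection via a batch-update auction algorithm. arXiv:2410.14901.
4. B. Bollobás, A. Thomason. Threshold functions. *Combinatorica* 7, 1987.
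5. D. Chakrabarty, Y. Chen, S. Khanna. A polynomial lower bound on the number of rounds for parallel submodular function minimization and matroid intersection. arXiv:2111.07474. Preliminary version in FOCS 2021.
6. D. Chakrabarty, A. Graur, H. Jiang, A. Sidford. Improved lower bounds for submodular function minimization. FOCS 2022. arXiv:2207.04342.
7. D. Chakrabarty, A. Graur, H. Jiang, A. Sidford. Parallel submodular function minimization. NeurIPS 2023. arXiv:2309.04643.
8. J. Duchi, P. Bartlett, M. Wainwright. Randomized smoothing for stochastic optimization. *SIAM J. Optim.* 22, 2012.
9. J. Edmonds. Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*, 1970.
10. A. Graur, H. Jiang, A. Sidford. Sparse submodular function minimization. FOCS 2023. arXiv:2309.16632.
11. Y. T. Lee, A. Sidford, S. C.-W. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS 2015. arXiv:1508.04874.
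12. L. Lovász. Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, 1983.
13. A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *J. Complexity* 10, 1994.
14. J. Ponniah, L.-L. Xie. Flow decomposition. arXiv:1801.04310.
15. A. Rakhlin, K. Sridharan. Optimization, learning, and games with predictable sequences. NIPS 2013.
16. J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
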